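\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[a4paper,text={6.1in,8.6in},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Symp}{\mathrm{Symp}^1(M)}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title[Robust tangencies of symplectic diffeomorphisms]{Robust tangencies and the strong Palis conjecture for symplectic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C20, 37C29, 37D30, 37J11.}
\keywords{homoclinic tangencies, Palis conjecture, symplectic diffeomorphisms, blenders}

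\begin{abstract}
We prove that, in dimension at least four, an open and dense set of $C^1$ symplectic diffeomorphisms are Anosov or have a $C^1$-robust homoclinic tangency, and that this fails on every surface. Far from partial hyperbolicity we obtain $C^1$-robust tangencies of large codimension.
\end{abstract}

\maketitle

\section{Hyperbolicity and robust tangencies in symplectic dynamics}

The examples of \cite{AS70,Ne70,Si72} showed that hyperbolic diffeomorphisms are not dense. Palis \cite{Pa00} proposed that two phenomena account for this. One is the \emph{heterodimensional cycle}, a cyclic connection between hyperbolic sets of different indices. The other is the homoclinic tangency. A hyperbolic set $\Lambda$ has a \emph{homoclinic tangency} if there are $P,Q\in\Lambda$ and $Y\in W^u(P)\cap W^s(Q)$ such that
$$
c=\dim\big(T_YW^u(P)\cap T_YW^s(Q)\big)>0 .
$$
The integer $c$ is its \emph{codimension}. The tangency is \emph{$C^r$-robust} (of codimension $c$) if $\Lambda$ is transitive and its continuation has a tangency (of codimension $c$) for every $C^r$-close map. Robust heterodimensional cycles are defined in the same way.

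The \emph{strong Palis conjecture}, in the form given by Bonatti and D\'iaz \cite{BD08,BD12}, asks that every diffeomorphism be $C^1$-approximated by a hyperbolic one, or by one with a $C^1$-robust heterodimensional cycle or tangency. It is the question behind the search for new robust mechanisms, such as the tangencies of large codimension of Barrientos and Raibekas \cite{BR17}. It holds for tame diffeomorphisms \cite{BD08}. For volume preserving maps in dimension at least three, heterodimensional cycles are dense outside the Anosov ones \cite{Cr13,AC13}. Proofs have recently been announced for surface diffeomorphisms \cite{Sh26} and for the non-robust version in any dimension \cite{YY26}; we do not use them. For arbitrary diffeomorphisms the conjecture is open, and we do not settle it.

In this paper we decide it for symplectic diffeomorphisms, in every dimension. Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, and let $\Symp$ be its group of $C^1$ symplectomorphisms. Perturbations are symplectic and $C^1$-small unless we say otherwise. In this class hyperbolic means Anosov, and every hyperbolic set has index $n$. So there are no heterodimensional cycles, and tangencies alone have to account for the lack of hyperbolicity.

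Newhouse \cite{Ne77} proved that tangencies of periodic orbits are dense outside the Anosov maps, but such tangencies disappear under perturbation. Robust symplectic tangencies have been constructed in the $C^2$ topology, on surfaces by Duarte \cite{Du99} and in higher dimension in \cite{BR18}. Symplectic blenders were introduced in \cite{NP12}. The density theorem for $C^1$-robust tangencies in \cite{BD12} assumes saddles of different indices, so it never applies here.

\subsection{The dichotomy}
Our main result is the strong Palis conjecture for symplectomorphisms.

\begin{mainthm}\label{thmA}
Let $\dim M\geq 4$. There is an open and dense subset of $\Symp$ in which every map is Anosov or has a $C^1$-robust homoclinic tangency.
\end{mainthm}

The tangency that we find also survives non-symplectic perturbations.

\subsection{Surfaces}
The restriction on the dimension is necessary.

\begin{mainthm}\label{thmB}
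Let $\dim M=2$. For a residual subset of $\Symp$, no hyperbolic set has a homoclinic tangency. In particular, no area preserving diffeomorphism has a $C^1$-robust tangency.
\end{mainthm}

On every surface the maps with an elliptic periodic point form a non-empty open set that contains no Anosov map. Hence \emph{the strong Palis conjecture holds in $\Symp$ if and only if $\dim M\geq4$}. Theorem~\ref{thmB} is the conservative counterpart of a theorem of Moreira \cite{Mo11}, whose perturbations do not preserve area.

\subsection{Tangencies of large codimension}
We call a periodic point \emph{$k$-elliptic} if the derivative of its return map has at least $k$ pairs of simple non-real eigenvalues of modulus one. A map is \emph{partially hyperbolic} if it has a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ with $E^s$ and $E^u$ non-trivial and, respectively, uniformly contracted and expanded.

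\begin{mainthm}\label{thmC}
Let $c\geq2$ and $c(c+1)<n$. Every $f\in\Symp$ with a $c(c+1)$-elliptic periodic point is approximated by maps with a $C^1$-robust homoclinic tangency of codimension $c$. Such maps are dense in the complement of the closure of the partially hyperbolic ones.
\end{mainthm}

The tangencies of large codimension in \cite{BR17,BR18,As22} are $C^2$-robust and occur in specially built examples. Those of Theorem~\ref{thmC} are $C^1$-robust and typical, but their codimension only reaches about $\sqrt n$. We do not claim that this bound is optimal.

\subsection{One-step skew-products}
Theorems~\ref{thmA} and~\ref{thmC} come from a universality statement. A \emph{one-step map} is a skew-product over a horseshoe whose fiber map depends only on the current symbol. Definition~\ref{d:contain} says what it means for a diffeomorphism to contain one.

\begin{mainthm}\label{thmD}
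Let $1\leq k<n$, and let $f\in\Symp$ have a $k$-elliptic periodic point. Given $C^\infty$ symplectomorphisms $\psi_1,\dots,\psi_d$ of $\R^{2k}$ and $R>0$, there are maps arbitrarily close to $f$ that contain the one-step map $(\psi_1,\dots,\psi_d)$ with radius $R$.
\end{mainthm}

Thus the skew-products used as models in \cite{NP12,BR17,BR18} occur, with arbitrary fiber maps of the plane, arbitrarily near every symplectomorphism of dimension at least four that is far from the Anosov ones.

\subsection{Structure of the paper}
Section~\ref{s:outline} describes the method and its sources, and Section~\ref{s:prelim} lists the tools. Section~\ref{s:criteria} gives two criteria for robust tangencies in one-step maps. In Section~\ref{s:constr} we build one-step maps from an elliptic orbit, and in Section~\ref{s:real} we deduce Theorems~\ref{thmA} and~\ref{thmC}. Section~\ref{s:surf} and the appendix prove Theorem~\ref{thmB}.

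\section{Outline of the method}\label{s:outline}

\subsection{From an elliptic orbit to a skew-product}
Near a $k$-elliptic point we create a periodic point whose return map is the identity on a center space of dimension $2k$ and is hyperbolic in the other directions. Because the dynamics is conservative, its strong stable and strong unstable manifolds can be connected. Along this loop the map is, after a perturbation, the product of an affine horseshoe and a linear map of the center. Each branch of the horseshoe spends a long time near the periodic point. During this time we apply a prescribed fiber map in many small steps, as in the universal dynamics of \cite{BD02}.

\subsection{Criteria for robust tangencies}
Two affine fiber maps give a blender \cite{BD96}, and a third folds an unstable manifold across it. The fold is reproduced under iteration, and this forces a tangency. The mechanism is that of the folding manifolds in \cite{BD12}; we give a short proof adapted to our model. For large codimension we put in the fiber a hyperbolic set that contains a disc, following the idea of \cite{Si72,As08}. Its stable leaves form a continuous family, and a degree argument finds a leaf with a degenerate contact.

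\subsection{Why surfaces are different}
The loop above needs a hyperbolic factor besides the center, and a surface has no room for one. There we remove tangencies in two steps. A fine zigzag confines them to finitely many segments. On these segments the stable and unstable laminations cut porous sets, which a bi-Lipschitz map can separate. We spread that map along a long wandering orbit of the segments. Spreading distortion along an orbit is Moreira's idea \cite{Mo11}, and piecewise smooth models with corners also appear in \cite{Sh26}. An explicit extension formula (Lemma~\ref{l:slide}) keeps the perturbation area preserving.

\section{Preliminaries}\label{s:prelim}

We use the standard theory of hyperbolic sets as in \cite{KH95}. Stable and unstable manifolds of hyperbolic sets of symplectomorphisms are Lagrangian.

\subsection{Generic properties}

\begin{thm}\label{t:generic}
The $C^\infty$ maps are dense in $\Symp$ \cite{Ze77}. Moreover, every $f$ in a residual subset of $\Symp$ has the following properties:
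\begin{enumerate}
\item $f$ is transitive \cite{ABC05};
\item $f$ is Anosov or has a $1$-elliptic periodic point \cite{Ne77};
\item $f$ is partially hyperbolic or has an $n$-elliptic periodic point \cite{SX06}.
\end{enumerate}
\end{thm}

\subsection{Perturbation tools}
We need Hayashi's connecting lemma \cite{Ha97} in its symplectic version \cite{WX00,ABC05}.

\begin{thm}\label{t:connect}
Let $\mathscr U$ be a neighborhood of $f$ in $\Symp$ and $x_0$ a non-periodic point. There is $N\geq1$ such that every neighborhood $V$ of $x_0$ contains a neighborhood $V'$ of $x_0$ with the following property. Suppose that $x,y$ lie outside $\Delta=\bigcup_{j=0}^Nf^j(V)$, and that both the forward orbit of $x$ and the backward orbit of $y$ meet $V'$. Then, for some $g\in\mathscr U$ equal to $f$ outside $\Delta$, the point $y$ is on the forward $g$-orbit of $x$.
\end{thm}

The next two lemmas are standard.

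\begin{lem}\label{l:local}
Let $\varphi$ be a germ of $C^1$ symplectomorphism of $\R^{2n}$ with $\varphi(0)=0$ and $\|D\varphi(0)-I\|<\delta$, where $\delta$ is small. There is a symplectomorphism that equals $\varphi$ near $0$, is supported in an arbitrarily small ball, and is $O(\delta)$-close to the identity in the $C^1$ topology.
\end{lem}
\begin{proof}
The germ has a $C^2$ generating function that vanishes to first order at $0$ and has Hessian $O(\delta)$ near $0$. Multiply it by a bump function $\chi(\cdot/r)$. For small $r$ the Hessian is still $O(\delta)$.
\end{proof}

So we may change slightly the derivative at a point of an orbit, or make an iterate affine near that point in Darboux charts, without moving the orbit.

\begin{lem}\label{l:extend}
On any given compact set, a $C^\infty$ symplectomorphism $\psi$ of $\R^{2k}$ agrees with the time-one map of a compactly supported time-dependent Hamiltonian.
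\end{lem}
\begin{proof}
The path $t^{-1}(\psi(tz)-\psi(0))$ joins $\psi-\psi(0)$ to a linear map, and the affine symplectic group is connected. So $\psi$ is symplectically isotopic to the identity. The isotopy is Hamiltonian, and we cut off its Hamiltonian far away.
\end{proof}

\subsection{One-step maps}
Let $1\leq k<n$. Write $B$ for the closed unit ball of $\R^{n-k}$ and $\omega_0$ for the standard form of $\R^{2k}$.

\begin{defi}\label{d:contain}
A map $g\in\Symp$ \emph{contains the one-step map} $(\psi_1,\dots,\psi_d)$ \emph{with radius} $R$ if there are a chart $(v,u,z)\in\R^{n-k}\times\R^{n-k}\times\R^{2k}$, integers $n_i\geq 1$ and invertible affine maps $S_i,U_i$ of $\R^{n-k}$ such that:
\begin{enumerate}
\item $\omega$ is a constant multiple of $\sum du_j\wedge dv_j+b\,\omega_0$, with $0<b<1$;
\item $\|DS_i\|,\|DU_i^{-1}\|\leq1/10$, the sets $S_i(B)$ are disjoint subsets of $\frac12B$, and so are the sets $U_i^{-1}(B)$;
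\item on a neighborhood of $\mathcal H_i=B\times U_i^{-1}(B)\times\{|z|\leq R\}$, the map $G_i=g^{n_i}$ is
$$G_i(v,u,z)=(S_i(v),U_i(u),\psi_i(z));$$
\item the sets $g^l(\mathcal H_i)$, for $1\leq i\leq d$ and $0\leq l<n_i$, are pairwise disjoint.
\end{enumerate}
\end{defi}

If a compact set is transitive and hyperbolic for the return map defined by the $G_i$, then its $g$-orbit is a transitive hyperbolic set of $g$. For a perturbation $g'$ of $g$ we write $G_i'=(g')^{n_i}$.

\section{Criteria: robust tangencies from one-step maps}\label{s:criteria}

\subsection{Tangencies of codimension one}
Let $k=1$ and $z=(s,t)$. Consider the area preserving maps
\begin{equation}\label{e:three}
\psi_\pm(s,t)=\Big(\frac23s,\ \frac32t\mp\frac34\Big),\qquad \psi_0(s,t)=(t,\,-s-t^2).
\end{equation}

\begin{prop}[criterion for codimension one]\label{p:one}
Suppose that $g$ contains $(\psi_+,\psi_-,\psi_0)$ with radius $10$. Then $g$ has a transitive hyperbolic set whose continuation has a homoclinic tangency of codimension one for every $C^1$-close diffeomorphism $g'$, symplectic or not.
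\end{prop}

\begin{proof}
Let $\mathcal Q$ be a small compact neighborhood of $(\mathcal H_+\cup\mathcal H_-)\cap\{|s|,|t|\leq3\}$. The maximal invariant set $\Gamma$ of the maps $G_\pm$ in $\mathcal Q$ is an affine horseshoe. It is conjugate to the full shift on two symbols and lies in $\{s=0,\,|t|\leq3/2\}$. The cone
$$\mathcal C=\{|(\dot u,\dot t)|\leq|(\dot v,\dot s)|\}$$
is strictly invariant under $DG_\pm^{-1}$. For $g'$ close to $g$ this remains true, and the continuation $\Gamma'$ is the maximal invariant set in $\mathcal Q$. Therefore, if the forward orbit of $Y$ under the maps $G'_\pm$ stays in $\mathcal Q$, then $Y$ lies on the stable manifold of a point of $\Gamma'$. A vector at $Y$ is tangent to this manifold exactly when all its forward images lie in $\mathcal C$.

\smallskip\noindent\emph{Discs.}
A \emph{disc} is the graph of a $C^1$ map $u\mapsto(v,s,t)$ on $B$, with derivative of norm at most $1/100$, $|v|\leq1$ and $|s|\leq2$. Its \emph{height} is the value of $t$ at $u=0$. Let $D$ be a disc of height $h\in[-2,1]$. If $g'$ is close to $g$, uniformly in $D$, then $G'_\pm(D\cap\mathcal Q)$ contains a disc $D_\pm$ whose height $h_\pm$ satisfies
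\begin{equation}\label{e:height}
\Big|h_\pm-\Big(\frac32h\mp\frac34\Big)\Big|<\frac1{50}.
\end{equation}
Indeed, $G_\pm$ multiplies slopes by at most $\frac32\cdot\frac1{10}$, it contracts $v$ and $s$, and $t$ differs from $h$ by at most $1/100$ on $D$. These estimates have room to spare, so they persist.

\smallskip\noindent\emph{Arches.}
An \emph{arch} is a family of discs $(D_\theta)_{\theta\in J}$, where $J$ is a compact interval, with the following properties. The parametrization by $(\theta,u)$ is a $C^1$ immersion. The height $h(\theta)$ equals $-2$ at both ends of $J$, and
$$h\geq-2\ \text{ on } J,\qquad \max_Jh\in[-1,1].$$

We claim that the image of an arch under $G'_+$ or under $G'_-$ contains an arch. Choose the sign $+$ if $\max h\geq0$, and the sign $-$ otherwise. The discs $(D_\theta)_\pm$ form a $C^1$ immersed family, by the implicit function theorem. By \eqref{e:height}, their maximal height has modulus at most $\frac34+\frac1{50}<1$. At the ends of $J$ their height is at most $-3+\frac34+\frac1{50}<-2$. Restricting to the closure of a component of $\{h_\pm>-2\}$ that contains a maximum point proves the claim.

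Let $P=(v_+,u_+,0,3/2)$ be the fixed point of $G_+$. Its unstable manifold contains $\{v=v_+,\,u\in B,\,s=0,\,|t|\leq2\}$. The image of this set under $G_0$ contains the discs
$$\{v=S_0(v_+),\ s=\theta,\ t=-\theta^2\},\qquad|\theta|\leq3/2 .$$
Their maximal height is $0$, and their height at the ends is $-9/4$. Compact pieces of unstable manifolds vary continuously in the $C^1$ topology. Hence, for $g'$ close to $g$, an unstable manifold of the orbit of the continuation of $P$ contains an arch $\Sigma$.

\smallskip\noindent\emph{The tangency.}
Applying the claim repeatedly gives a sequence of signs, and arches $\Sigma_j$ contained in the successive images of $\Sigma$. The height of $\Sigma_j$ has an interior maximum. There the curve $\Sigma_j\cap\{u=0\}$ has a non-zero tangent vector with $\dot u=\dot t=0$, which lies in $\mathcal C$. Pull it back to a unit vector $w_j$ tangent to $\Sigma$ at a point $Y_j$. The first $j$ points of the orbit of $Y_j$ are in $\mathcal Q$, and the corresponding images of $w_j$ are in $\mathcal C$.

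Let $(Y,w)$ be a limit of $(Y_j,w_j)$. Then $Y$ lies on a stable manifold of $\Gamma'$, and $w$ is tangent both to this manifold and to $\Sigma$. The disc of $\Sigma$ through $Y$ has dimension $n-1$ and no non-zero tangent vector in $\mathcal C$. So the codimension is exactly one.
\end{proof}

\subsection{Tangencies of large codimension}
Fix $c\geq2$ and put $e=c(c+1)/2$. Write $q=(\xi,\zeta)\in\R^e\times\R^{n-e}$, with $\xi=(\xi_{ij})_{1\leq i\leq j\leq c}$, and set
$$
F(q)=\frac16\sum_i\xi_{ii}^3+\sum_{i<j}\Big(\xi_{ij}\xi_{ii}\xi_{jj}+\frac12\xi_{ij}^2\Big)+\frac12|\zeta|^2 .
$$

\begin{lem}\label{l:degree}
There are $r\in(0,1/10)$ and $\epsilon>0$ with the following property. Let $\Phi$ and $\ell_\tau$, for $\tau\in\R^e$ with $|\tau|\leq r$, be $C^1$ maps from $\{|q|\leq r\}$ to $\R^n$ with symmetric derivatives. Assume that $\ell_\tau$ is continuous in $\tau$ for the $C^1$ topology, that $\|\Phi-\nabla F\|_{C^1}<\epsilon$, and that $\|\ell_\tau-(\tau,0)\|_{C^1}<\epsilon$. Then, for some $(q,\tau)$,
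$$\Phi(q)=\ell_\tau(q)\quad\text{and}\quad\dim\ker\big(D\Phi(q)-D\ell_\tau(q)\big)=c .$$
\end{lem}

\begin{proof}
Write symmetric matrices in blocks as $A=\left(\begin{smallmatrix}A_1&A_2\\A_2^T&A_3\end{smallmatrix}\right)$, where $A_1$ corresponds to the variables $\xi_{11},\dots,\xi_{cc}$. If $A_3$ is invertible, then $A$ has a kernel of dimension $c$ exactly when $\sigma(A)=A_1-A_2A_3^{-1}A_2^T$ vanishes. So we look for a zero of the continuous map
$$\Theta(q,\tau)=\big(\Phi(q)-\ell_\tau(q),\ \sigma(D\Phi(q)-D\ell_\tau(q))\big)\in\R^n\times\R^e .$$
Let $\Theta_0$ be this map for $\Phi=\nabla F$ and $\ell_\tau=(\tau,0)$. The Hessian of $F$ has $A_1=(\xi_{ij})$, $A_2=O(|q|)$ and $A_3=I$. Thus $\Theta_0(0)=0$ and
$$D\Theta_0(0)(q,\tau)=\big(D^2F(0)q-(\tau,0),\ \xi\big).$$
If this vanishes, then $\xi=0$, and then $\zeta=0$ and $\tau=0$. So $\Theta_0$ is a local diffeomorphism, and it has degree $\pm1$ on a small ball. Every uniformly close continuous map has a zero in that ball.
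\end{proof}

\begin{prop}[criterion for large codimension]\label{p:large}
Let $k=c(c+1)<n$. There are $C^\infty$ symplectomorphisms $\psi_0,\psi_1$ of $\R^{2k}$ and $R>0$ such that every $g$ containing $(\psi_0,\psi_1)$ with radius $R$ has a $C^1$-robust homoclinic tangency of codimension~$c$.
\end{prop}

\begin{proof}
\emph{The map $\psi_1$.} Take a $C^\infty$ diffeomorphism of the plane with a mixing one-dimensional hyperbolic attractor that contains a fixed point \cite{Pl74}. Let $\phi$ be the product of $e$ copies of it, acting on $\R^k$. Let $\psi_1$ be the cotangent lift of $\phi$. Along the zero section its derivative is $D\phi\oplus(D\phi^T)^{-1}$. Hence the product of the attractors is a transitive hyperbolic set $\mathcal A$ of $\psi_1$. It contains a fixed point $a$, and a smooth $e$-dimensional disc through $a$ inside $W^u(a)$.

Choose affine Darboux coordinates $(q,p)$ centered at $a$, with $E^s(a)=\{p=0\}$ and $E^u(a)=\{q=0\}$, in which this disc is parametrized by $a_\tau=(0,(\tau,0))+o(|\tau|)$. The local stable manifolds of the points $a_\tau$ are graphs $p=\lambda_\tau(q)$, continuous in $\tau$ for the $C^1$ topology, and $D\lambda_0(0)=0$. Therefore
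$$\eta^{-1}\lambda_{\eta\tau}(\eta\,\cdot)\longrightarrow(\tau,0)\qquad\text{as }\eta\to0,$$
in the $C^1$ topology on $\{|q|\leq r\}$, uniformly for $|\tau|\leq r$. Fix $\eta<1$ so small that the error is less than $\epsilon/2$.

\smallskip\noindent\emph{The map $\psi_0$.} Let $F_k$ be the function $F$ with $k$ variables in place of $n$. Near $a$, the manifold $W^u(a)$ is a graph $q=\nabla\varphi(p)$, and we extend $\varphi$ smoothly to $\R^k$. Define $\psi_0$ by applying, in this order,
$$(q,p)\mapsto(q-\nabla\varphi(p),p),\quad(q,p)\mapsto(p,-q),\quad(q,p)\mapsto(q,p+\eta\nabla F_k(q/\eta)).$$
If $\eta$ is small, $\psi_0$ sends a piece of $W^u_{loc}(a)$ onto the graph of $\eta\nabla F_k(\cdot/\eta)$ over $\{|q|\leq\eta r\}$. Choose $R$ so large that $\mathcal A$ and its local invariant manifolds lie in $\{|z|<R\}$.

\smallskip\noindent\emph{The tangency.} Let $(v_1,u_1)$ be the fixed point of $(S_1,U_1)$, and let $\Gamma=\{(v_1,u_1)\}\times\mathcal A$. This is a transitive hyperbolic set of $G_1$. The stable manifold of $(v_1,u_1,a_\tau)$ contains
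$$\{v\in B,\ u=u_1,\ p=\lambda_\tau(q)\}.$$
With $v_0=S_0(v_1)$, the image under $G_0$ of the unstable manifold of $(v_1,u_1,a)$ contains
$$\{v=v_0,\ u\in B,\ p=\eta\nabla F_k(q/\eta),\ |q|\leq\eta r\}.$$
Introduce the coordinates
$$\bar q=\Big(\frac q\eta,\ \frac{(u-u_1)+(v-v_0)}{\eta\sqrt b}\Big),\qquad\bar p=\Big(\frac p\eta,\ \frac{u-u_1}{\eta\sqrt b}\Big).$$
In them $\omega$ is a multiple of $\sum d\bar p_j\wedge d\bar q_j$. Over $\{|\bar q|\leq r\}$, the unstable manifold above is the graph of $\nabla F$. The stable manifold of $(v_1,u_1,a_{\eta\tau})$ is a graph that is $\epsilon/2$-close to the constant $(\tau,0)$.

Let $g'\in\Symp$ be close to $g$. The continuations of the points $(v_1,u_1,a_{\eta\tau})$ depend continuously on $\tau$. Compact pieces of invariant manifolds depend continuously on the point and on the map. So we obtain $C^1$ graphs $\Phi$ and $\ell_\tau$ as in Lemma~\ref{l:degree}; their derivatives are symmetric because the graphs are Lagrangian. The lemma gives a tangency of codimension $c$.
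\end{proof}

\section{Constructions: one-step maps from an elliptic orbit}\label{s:constr}

In this section $f$ has a $k$-elliptic periodic point and $1\leq k<n$.

\subsection{A strong homoclinic loop}

\begin{lem}\label{l:loop}
Arbitrarily close to $f$ there is a map $g$ with a periodic point $P$, of period $\pi$, and a Darboux chart $(v,u,z)$ centered at $P$, with $z\in\R^{2k}$, such that:
\begin{enumerate}
\item near $P$ the map $g^\pi$ is linear and equals $L=A_s\oplus A_u\oplus I$, where $A_s$ and $A_u^{-1}$ have spectral radius less than one;
\item some non-periodic orbit converges to the orbit of $P$ in the future along $E^s=\{u=0,z=0\}$, and in the past along $E^u=\{v=0,z=0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: a neutral periodic point.} By Lemma~\ref{l:local} we may assume that the return map of the elliptic point is linear near it and has simple spectrum. Its eigenvalues of modulus one form $k_0\geq k$ pairs, and we may assume that they are roots of unity. A typical nearby point $P$ of the center space is then periodic. The derivative of its return map is the identity on that space of dimension $2k_0$, and is hyperbolic on a complement. By another small change of the derivative, we make $k_0-k$ of the neutral pairs hyperbolic. We get a map $f_1$ with
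$$Df_1^\pi(P)=A\oplus I_{2k},$$
where $A$ is hyperbolic of size $2(n-k)>0$.

\smallskip\noindent\emph{Step 2: the connection.} Perturb $f_1$, by an amount as small as we like, so that $P$ becomes hyperbolic. For all maps $g$ in a small open set $\mathscr V$, its orbit has a continuation $O$, and the derivative of the return map is close to $A\oplus I$. So $O$ has strong stable and strong unstable manifolds $W^{ss}$ and $W^{uu}$ of dimension $n-k$, whose compact pieces vary continuously. The map $g\mapsto\overline{W^{uu}}$ is lower semicontinuous. By Theorem~\ref{t:generic}, we can choose a transitive $g\in\mathscr V$ at which it is continuous.

We show that $W^{uu}$ is dense, by the argument of \cite{MP02}. Take $x_0\in W^{uu}\setminus O$, and a point $y$ outside the orbit of $x_0$. Apply Theorem~\ref{t:connect} at $x_0$ with $x=g^{-1}(x_0)$. Choose $V$ so small that $\Delta$ misses a neighborhood of $y$ and a neighborhood of the closure of the backward orbit of $x$. By transitivity, points $y'$ arbitrarily near $y$ have backward orbits that meet $V'$. The resulting perturbation keeps $x$ in $W^{uu}$, so it puts $y'$ in $W^{uu}$. By continuity, $y\in\overline{W^{uu}}$ for $g$ itself.

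Now take $x_0\in W^{ss}\setminus O$. If $x_0\notin W^{uu}$, apply Theorem~\ref{t:connect} at this point with $y=g^{N+1}(x_0)$. Choose $V$ so that $\Delta$ stays away from a compact local strong unstable manifold of $O$, and from the closure of the forward orbit of $y$. By density, some point $x$ of this local manifold has a forward orbit that meets $V'$. In either case we obtain a map with a point $Y\in(W^{ss}\cap W^{uu})\setminus O$.

\smallskip\noindent\emph{Step 3: the linear model.} After an affine change of chart close to the identity, the derivative of the return map is $A_s\oplus A_u\oplus A_c$, with $A_c$ as close to $I$ as we wish. Make the return map linear near the periodic point, which we still call $P$. This perturbation is arbitrarily small, so $W^{ss}$ and $W^{uu}$ still pass near $Y$. A small translation, supported in a fixed ball around $Y$ that contains no other point of its orbit, makes them meet again.

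Let $H_c(z)$ be a small quadratic Hamiltonian whose time-one map is $A_c^{-1}$. Precompose with the time-one map of $\chi(\cdot/r)H_c(z)$, where $\chi$ is a bump function of $(v,u,z)$ equal to $1$ near the origin. This perturbation has size $O(\|A_c-I\|)$ for every $r$, and it fixes $\{z=0\}$ pointwise. For small $r$, the homoclinic orbit meets its support only inside $\{z=0\}$, so it is unchanged. Near $P$ the return map is now $A_s\oplus A_u\oplus I$.
\end{proof}

\subsection{An affine transition}

\begin{lem}\label{l:affine}
In Lemma~\ref{l:loop} we may also require the following. The homoclinic orbit contains points $Y^-=(0,u^-,0)$ and $Y^+=(v^+,0,0)=g^\ell(Y^-)$. The identity $g^\pi=L$ holds on a neighborhood of
$$\{P\}\cup\{L^jY^+:j\geq0\}\cup\{L^{-j}Y^-:j\geq1\}.$$
Near $Y^-$, for some invertible matrices $B_s,B_u$ and a symplectic matrix $B_c$,
\begin{equation}\label{e:trans}
g^\ell(v,u,z)=\big(v^++B_sv,\ B_u(u-u^-),\ B_cz\big).
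\end{equation}
\end{lem}

\begin{proof}
The spaces $E^s$ and $E^u$ are isotropic and are put in duality by $\omega$. The center space $E^c$ is their symplectic complement. Along the homoclinic orbit, let $G^u$ be the transport of $E^u$ from the far past, and $G^s$ the transport of $E^s$ from the far future. After a small change of the derivative at one point, $\omega$ puts $G^s$ and $G^u$ in duality. Let $G^c$ be their symplectic complement.

In the far future $G^s=E^s$, and $G^u$ is transverse to $(E^s)^\omega=E^s\oplus E^c$. So $G^u$ converges to $E^u$ under iteration of $L$. In the far past $G^u=E^u$, and $G^s$ converges to $E^s$. The symplectic group acts transitively on pairs of isotropic subspaces in duality of a given dimension. Hence, far enough in either direction, a symplectic matrix close to the identity takes $(G^s,G^u)$ to $(E^s,E^u)$. It also takes $G^c$ to $E^c$.

Use Lemma~\ref{l:local} to insert one such correction in the future and the inverse of one in the past. Choose $Y^-$ before and $Y^+$ after all the modified points. Then $Dg^\ell(Y^-)$ preserves $E^s$, $E^u$ and $E^c$. A last application of Lemma~\ref{l:local}, between $Y^-$ and $Y^+$, makes $g^\ell$ affine near $Y^-$.
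\end{proof}

\subsection{Proof of Theorem~\ref{thmD}}
Let $g$ be given by Lemma~\ref{l:affine}. By Lemma~\ref{l:extend}, there are compactly supported Hamiltonians $K_i(t,z)$ whose time-one maps equal $B_c^{-1}\psi_i$ near $\{|z|\leq R\}$.

\smallskip\noindent\emph{The horseshoe.} For small $a>0$ and large $m$, set
\begin{align*}
\mathcal B&=\{|v-v^+|\leq a,\ |u|\leq a,\ z=0\},\\
H_m&=\{|v-v^+|\leq a,\ |B_u(A_u^mu-u^-)|\leq a,\ z=0\}\subset\mathcal B .
\end{align*}
The set $L^j(H_m)$ is close to $L^jY^+$ for $0\leq j\leq m/2$, and close to $L^{j-m}Y^-$ for $m/2\leq j\leq m$. The error is $O(a)$ plus a term that tends to zero as $m\to\infty$. So, near $H_m$, the map $g^{m\pi+\ell}$ is $L^m$ followed by \eqref{e:trans}, and it sends $H_m$ into $\mathcal B$.

The point $Y^+$ is isolated in the closure of its orbit, and the intermediate iterates of $H_m$ stay near the rest of that closure. Hence they miss $\mathcal B$ once $a$ is fixed small enough and $m$ is large. That is, $m\pi+\ell$ is the first return time of $H_m$ to $\mathcal B$.

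Choose distinct large integers $m_1,\dots,m_d$ and put $n_i=m_i\pi+\ell$. By the first return property, the sets $g^l(H_{m_i})$ with $0\leq l<n_i$ are pairwise disjoint, and so are the sets $g^{n_i}(H_{m_i})$. In the coordinates $\bar v=(v-v^+)/a$ and $\bar u=u/a$, the return map near $H_{m_i}$ is $(S_i,U_i,B_c)$, where
$$S_i(\bar v)=a^{-1}B_sA_s^{m_i}(v^++a\bar v),\qquad U_i(\bar u)=a^{-1}B_u(aA_u^{m_i}\bar u-u^-).$$
For large $m_i$ these maps satisfy item (2) of Definition~\ref{d:contain}.

\smallskip\noindent\emph{The fiber maps.} For $0\leq j<m_i$, take a bump function $\chi_{ij}(v,u)$ equal to $1$ near $L^j(H_{m_i})$. Choose the supports pairwise disjoint, and so small that, inside $\{z=0\}$, they miss all the other sets $g^l(H_{m_{i'}})$. For small $\rho>0$, let $h_{ij}$ be the flow, from time $j/m_i$ to time $(j+1)/m_i$, of the Hamiltonian
$$\chi_{ij}(v,u)\,\rho^2K_i(t,z/\rho).$$
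Its support lies within $O(\rho)$ of $\{z=0\}$. Its second derivatives are bounded by a constant times $\|K_i\|_{C^2}$, plus $O(\rho)$. So, if we first take the $m_i$ large and then $\rho$ small, the composition $h$ of all the $h_{ij}$ is arbitrarily $C^1$-close to the identity.

Where $\chi_{ij}=1$, the map $h_{ij}$ acts only on $z$, by the rescaled flow of $K_i$. The map $L$ does not act on $z$. Hence, in the coordinate $\bar z=z/\rho$, the fiber component of $(g\circ h)^{n_i}$ is $B_c\circ B_c^{-1}\psi_i=\psi_i$ near $\{|\bar z|\leq R\}$. The base component is unchanged. Items (1) and (4) of Definition~\ref{d:contain} hold for small $\rho$, with $b=(\rho/a)^2$. \qed

\section{Realizations: Proofs of Theorems~\ref{thmA} and~\ref{thmC}}\label{s:real}

\subsection{Proof of Theorem~\ref{thmA}}
Being Anosov and having a $C^1$-robust tangency are both open conditions. Consider a non-empty open set that contains no Anosov map. By Theorem~\ref{t:generic}, it contains a map with a $1$-elliptic periodic point. Since $n\geq2$, Theorem~\ref{thmD} applies with $k=1$ and the three maps \eqref{e:three}. By Proposition~\ref{p:one}, the open set contains a map with a $C^1$-robust tangency. \qed

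\subsection{Proof of Theorem~\ref{thmC}}
Apply Theorem~\ref{thmD} with $k=c(c+1)$ to the maps of Proposition~\ref{p:large}. This proves the first statement. By Theorem~\ref{t:generic}, maps with an $n$-elliptic point are dense in the complement of the closure of the partially hyperbolic ones. This gives the second. \qed

\section{Removal of tangencies on surfaces: Proof of Theorem~\ref{thmB}}\label{s:surf}

Now $\dim M=2$. We fix a Riemannian metric whose area form is $\omega$.

\subsection{Stable and unstable sets}
Let $\Lambda$ be a hyperbolic set of some map. Choose compact neighborhoods $Q,Q',Q''$ of $\Lambda$, each contained in the interior of the next. Take them small, and take an open neighborhood $\mathscr U$ of the map, so that all $g\in\mathscr U$ have common stable and unstable cone fields on $Q''$. Set
$$S_g=\bigcap_{j\geq0}g^{-j}(Q),\qquad U_g=\bigcap_{j\geq0}g^j(Q),\qquad U^m_g=g^m(U_g).$$
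Define $S_g',U_g'$ and $S_g'',U_g''$ in the same way from $Q'$ and $Q''$. Note that $g(S_g)\subset S_g$ and $U_g^{m-1}\subset U_g^m$. We use two standard facts and their unstable versions.
\begin{enumerate}[label=(H\arabic*)]
\item Every $x\in S''_g$ has a stable line $E^s_g(x)$, continuous in $(g,x)$. The points of $S'_g$ have local stable curves of uniform size, which are tangent to these lines and form a lamination. The curves through $S_g$ lie in $S_g'$, and those through $S_g'$ lie in $S_g''$.
\item The set $S_g$ is upper semicontinuous in $g$, even for the $C^0$ topology.
\end{enumerate}
Extend the unstable lines $E_g^u$ by iteration, and put
$$T_m(g)=\{x\in S_g\cap U^m_g:\ E^s_g(x)=E^u_g(x)\}.$$
This set is compact and upper semicontinuous in $g$, and $T_0(g)$ is empty. If a hyperbolic set of $g$ in the interior of $Q$ has a tangency, then an iterate of the tangency lies in some $T_m(g)$.

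\begin{prop}\label{p:remove}
For every $m$, the open set $\{g\in\mathscr U:T_m(g)=\emptyset\}$ is dense in $\mathscr U$.
\end{prop}

Theorem~\ref{thmB} follows by Baire's theorem. Indeed, by second countability, countably many choices of $(Q,Q',Q'',\mathscr U)$ cover all hyperbolic sets of all maps.

\subsection{Two lemmas}
A compact subset of an arc is \emph{porous} if there is $\kappa>0$ such that every short enough subarc, of length $r$, contains a closed subarc of length $\kappa r$ that misses the set. The next lemma is proved in the appendix.

\begin{lem}\label{l:porous}
Let $f\in\mathscr U$ be $C^\infty$ and not Anosov. If a smooth compact arc $I$ is transverse to $E_f^s$ at the points of $S'_f\cap I$, then $S'_f\cap I$ is porous. The same holds for $E^u_f$ and $f^m(U'_f)$.
\end{lem}

\begin{lem}[sliding along an arc]\label{l:slide}
Let $J$ be a smooth embedded arc, parametrized by length. Let $J_0$ be a compact subset of its interior, $W$ a neighborhood of $J$, and $A>0$. Consider smooth vector fields $w$ on $J$, supported in $J_0$, with $|w'|\leq A$. If $\sup|w|$ is small enough, then $w$ extends to a Hamiltonian vector field supported in the interior of $W$, of size $O(\sup|w|)$ and with derivative at most $C_0A$. The constant $C_0$ is universal, and the extension is linear in $w$.
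\end{lem}

\begin{proof}
Take Darboux coordinates $(x,y)$ near $J$, with $J\subset\{x=0\}$, that are orthonormal along $J$. Put
$$H(x,y)=\frac12\int_{y-x}^{y+x}w(t)\,dt .$$
Then $H_x(0,y)=w(y)$ and $H_y(0,y)=0$. Moreover, the first derivatives of $H$ are bounded by $\sup|w|$, the second derivatives by $A$, and $|H|\leq|x|\sup|w|$. Multiply $H$ by a bump function $\chi(x/\beta)$. Here $\beta$ is fixed so small that the support lies in the interior of $W$ and the chart is almost isometric on it. The cut-off adds $O(\sup|w|/\beta)$ to the second derivatives. Up to sign, this is the required Hamiltonian.
\end{proof}

\subsection{Proof of Proposition~\ref{p:remove}}
We use induction on $m$.

\smallskip\noindent\emph{Step 1: localization.}
It is enough to prove density near a map $f_0$ with $T_{m-1}(f_0)=\emptyset$. For such a map, $T_m(f_0)$ misses $f_0(S_{f_0})\cup U_{f_0}^{m-1}$, since a point of the intersection, or its preimage, would belong to $T_{m-1}(f_0)$.

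Cover $T_m(f_0)$ by the interiors of finitely many small closed squares $B$ in Darboux charts $(x,y)$, each contained in the interior of a larger closed square $V$. By (H1) and (H2) we can do this so that, for all $g$ in a neighborhood $\mathscr V$ of $f_0$:
\begin{enumerate}[label=(\alph*)]
\item the squares $B$ cover $T_m(g)$;
\item $V$ misses $g(S_g)\cup U_g^{m-1}$;
\item the lines $E^s_g$ on $S_g'\cap V$ and $E^u_g$ on $g^m(U_g')\cap V$ have slopes in $[-1,1]$.
\end{enumerate}
It suffices to show, for one such square, that the open condition $T_m(g)\cap B=\emptyset$ is dense in $\mathscr V$. Let $f\in\mathscr V$ be $C^\infty$. If $f$ is Anosov, then $T_m(f)=\emptyset$, so we assume that it is not. We drop the subscript $f$ from the notation, and fix a small $\epsilon>0$.

\smallskip\noindent\emph{Step 2: isolating the tangencies.}
On $X=S\cap U^m\cap B$, let $\theta$ be the slope of $E^u$ minus the slope of $E^s$. By Lemma~\ref{l:porous}, the two laminations cut vertical segments in totally disconnected sets. So a small continuum in $X$ lies in one stable curve and in one unstable curve. It follows that $\theta$ vanishes on every component of $X$ that is not a point.

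In a compact space every component has a basis of clopen neighborhoods. Hence $X$ is a disjoint union of compact sets $X_0$ and $X_1$, with $|\theta|<\epsilon/2$ on $X_0$ and $\theta\neq0$ on $X_1$. Let $N_0$ and $N_1$ be disjoint compact neighborhoods of these sets in the interior of $V$. By (H1), (H2) and compactness, there is $\delta\in(0,\epsilon)$ with the following property.
\begin{enumerate}[label=($*$)]
\item Let $f_1$ be $\delta$-close to $f$, and let $Y\in S_{f_1}\cap B$ and $Y'\in U^m$ be $\delta$-close. Then either $Y\in N_0$ and the slopes of $E^s_{f_1}(Y)$ and $E^u(Y')$ differ by less than $\epsilon/2$, or $Y\in N_1$ and these slopes are different.
\end{enumerate}

\smallskip\noindent\emph{Step 3: the zigzag.}
Let $\sigma_0$ be a $2$-periodic triangular wave with mean zero, slopes $\pm1$ and corners at the integers. Let $\sigma_\eta$ be its convolution with an even smoothing kernel supported in $[-\eta,\eta]$, and let $Z_\eta$ be the periodic primitive of $\sigma_\eta$ with mean zero. Take a bump function $\chi$, supported in the interior of $V$, equal to $1$ near $N_0$ and to $0$ near $N_1$. Let $h_\eta$ be the time-one map of the Hamiltonian
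$$\epsilon\rho^2\chi(x,y)\,Z_\eta(x/\rho).$$
Its first derivatives are $O(\rho)$ and its second derivatives are at most $\epsilon+O(\rho)$, uniformly in $\eta$.

Fix $\rho$ so small that the following holds for all $\eta$. The map $h_\eta$ is $O(\epsilon)$-close to the identity in the $C^1$ topology and moves points by less than $\delta$. Its inverse is the identity near $N_1$. With the appropriate sign convention,
\begin{equation}\label{e:shear}
h_\eta^{-1}(x,y)=\big(x,\ y-\epsilon\rho\,\sigma_\eta(x/\rho)\big)\qquad\text{near }N_0 .
\end{equation}
As $\eta\to0$, the maps $h_\eta$ converge uniformly to a homeomorphism $h_0$. Let $I$ be the finite union of the vertical segments $V\cap\{x\in\rho\mathbb Z\}$, and set
$$K=S\cap I\cap N_0,\qquad K'=h_0(U^m)\cap I\cap N_0 .$$
On each segment, $K'$ lies in a translate of $U^m\cap I$, by \eqref{e:shear}. So $K'$ and $S'\cap I$ are porous, with a common constant $\kappa$.

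\smallskip\noindent\emph{Step 4: separating two porous sets.}
We claim that there is $C=C(\kappa)$ with the following property. For every small $r$, each vertical line of $I$ has an increasing $C^\infty$ diffeomorphism $\phi$ with
\begin{equation}\label{e:phi}
C^{-1}\leq\phi'\leq C,\qquad|\phi-\id|\leq Cr,\qquad\phi(K')\cap S'=\emptyset .
\end{equation}
Divide the line into consecutive intervals of length $r$, numbered by the integers. In the interval number $2i$ choose a subinterval $G_i$ of length $\kappa r$ that misses $K'$. In the interval number $2i+1$ choose a subinterval $G_i'$ of length $\kappa r$ that misses $S'\cap I$. Map the interval between $G_i$ and $G_{i+1}$ affinely onto $G_i'$. Map $G_i$ onto the interval between $G'_{i-1}$ and $G_i'$, smoothing the corners inside $G_i$. All these intervals have lengths between $\kappa r$ and $3r$, which proves the claim.

The isotopy $\phi_\tau=(1-\tau)\,\id+\tau\phi$ is generated by vector fields $w_\tau$ with $|w_\tau|\leq Cr$ and $|w_\tau'|\leq C^2$.

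\smallskip\noindent\emph{Step 5: spreading $\phi$ along the orbit.}
We construct $f_1$, $\delta$-close to $f$, such that
\begin{equation}\label{e:goal}
S_{f_1}\cap K'=\emptyset,\qquad U^m_{f_1}\subset U^m,\qquad E^u_{f_1}=E^u\ \text{ on }U^m_{f_1}.
\end{equation}
Fix an integer $N$ much larger than $C_0C^2/\delta$. By (b), the set $K$ lies in $S\setminus f(S)$ and misses $U^{m-1}$. So the compact sets $f(K),\dots,f^N(K)$ are pairwise disjoint, and they miss $U^m\cup f^{N+1}(S)$. Choose a finite union of arcs $I'$ that is a neighborhood of $K$ in $I$, and pairwise disjoint compact neighborhoods $W_j$ of $f^j(I')$ for $1\leq j\leq N$. Take them so small that $W=\bigcup W_j$ misses $U^m\cup f^{N+1}(S)$. All of this is independent of $r$, which we now let tend to zero.

Multiply $w_\tau$ by a fixed bump function, supported in the interior of $I'$ and equal to $1$ near $K$. Push the result forward by $f^j$. With respect to arc length, the new vector field has size $O(r)$ and derivative at most $C^2+O(r)$. Here the implied constants depend on $N$ but not on $r$. Extend it to $W_j$ by Lemma~\ref{l:slide}, and let $\gamma_j$ be the flow from time $(j-1)/N$ to time $j/N$. Put
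$$f_1=\gamma_N\circ\dots\circ\gamma_1\circ f .$$
The supports of the $\gamma_j$ are disjoint. So, for small $r$, the map $f_1$ is $\delta$-close to $f$ in the $C^1$ topology, and it converges uniformly to $f$ as $r\to0$.

By (H2), for small $r$ the sets $U^m_{f_1}$ and $f_1^{N+1}(S_{f_1})$ miss $W$. Hence the backward $f_1$-orbits of the points of $U^m_{f_1}$ are $f$-orbits. This gives the last two assertions in \eqref{e:goal}.

Suppose that $Y\in S_{f_1}\cap K'$. By (H2), $Y$ is close to $K$, so
$$f_1^j(Y)=f^j(\phi_{j/N}(Y))\qquad\text{for }0\leq j\leq N .$$
Later iterates avoid $W$, so $f_1^j(Y)=f^j(\phi(Y))$ for all $j\geq N$. Thus $f^j(\phi(Y))$ lies in $Q$ for $j\geq N$, and within $O(r)$ of $Q$ for $j<N$. This means that $\phi(Y)\in S'$, contrary to \eqref{e:phi}. So \eqref{e:goal} holds.

\smallskip\noindent\emph{Step 6: conclusion.}
By \eqref{e:goal} and compactness, if $\eta$ is small, then no point of $S_{f_1}\cap h_\eta(U^m)\cap N_0$ lies within $\eta\rho$ of the lines $\{x\in\rho\mathbb Z\}$. Fix such an $\eta$ and put $g=h_\eta\circ f_1$. This map is $O(\epsilon)$-close to $f$, so it belongs to $\mathscr V$.

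Suppose that $Y\in T_m(g)\cap B$, and let $Y'=h_\eta^{-1}(Y)$. By (b), the $g$-orbit of $Y$ visits $V$ only at time zero. Together with \eqref{e:goal}, this gives
$$Y\in S_{f_1},\quad E^s_g(Y)=E^s_{f_1}(Y),\qquad Y'\in U^m,\quad E^u_g(Y)=Dh_\eta\,E^u(Y').$$
We apply ($*$). If $Y\in N_1$, then $h_\eta$ is the identity near $Y$, and the two lines are different. If $Y\in N_0$, then $Y$ is away from the corners. By \eqref{e:shear}, $Dh_\eta$ adds $\pm\epsilon$ to slopes there, so the slopes of $E_g^s(Y)$ and $E_g^u(Y)$ differ by more than $\epsilon/2$. Both cases contradict $Y\in T_m(g)$. Hence $T_m(g)\cap B=\emptyset$. \qed

\appendix
\section{Proof of the porosity lemma}

We prove Lemma~\ref{l:porous} for $S'$. The unstable statement follows by applying it to $f^{-1}$ and the arc $f^{-m}(I)$.

A hyperbolic set of positive area of a $C^2$ area preserving diffeomorphism of a closed connected surface is the whole surface \cite{BV04}. Since $f$ is not Anosov, the maximal invariant set in $Q''$ has zero area. It contains every recurrent point of $S''$. By Poincar\'e recurrence, $S''$ has zero area.

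It follows that $S'$ contains no non-trivial Lipschitz arc tangent to the closed unstable cones. Otherwise the local stable curves through this arc, which lie in $S''$, would cover an open set. Fix a small $\ell_0>0$. By the Arzel\`a--Ascoli theorem and the compactness of $S'$, there is $\kappa_0>0$ such that every arc of length $\ell_0$ in $Q''$ tangent to the unstable cones has a subarc of length $\kappa_0$ that misses $S'$.

Let $J\subset I$ be a short subarc that meets $S'$. As long as its iterates are short, they stay in $Q''$. By transversality and compactness, they are tangent to the unstable cones after a bounded number of steps. From then on their lengths grow exponentially and their curvatures stay bounded. Let $j$ be the first time at which the length reaches $\ell_0$. Since $f$ is $C^2$, the distortion of $f^j$ on $J$ is bounded independently of $J$. The arc $f^j(J)$ has a subarc of length $\kappa_0$ that misses $S'$. Its preimage misses $S'$ too, because $f(S')\subset S'$, and it occupies a definite fraction of $J$. \qed

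\end{document}
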